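# Ballistic large deviations of the Toda chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish a large deviation principle for the transport along a space-time ray in the infinite Toda chain at thermal equilibrium. It holds at speed $t$, for every temperature, pressure and ray. It describes jointly the displacement of a particle and the time-integrated currents of momentum, of energy and of any Lipschitz function of the Lax matrix. The rate function is an explicit relative entropy, whose reference density is weighted by a logarithmic potential of variable sign. The proof rests on an exact expression of the Gibbs measure in separated variables, recentred at a site in the bulk of the chain.

## 1 Introduction

Toda [To] proposed his chain of particles with exponential repulsion as a nonlinear lattice that carries solitons. Flaschka [Fl] and Manakov [Ma] found its Lax matrix, and Moser [Mo] linearised the finite open chain. With random initial data, the chain has become a principal test case for generalised hydrodynamics. That theory treats it as a dense gas of quasi-particles labelled by the eigenvalues of the Lax matrix [Do, Sp2].

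The static part of this picture is well understood. Spohn [Sp1] related the density of states to high-temperature $\beta$-ensembles, and Guionnet and Memin [GM] proved a large deviation principle (LDP) for the spectral measure. Grava, Guionnet, Kozlowski and Little [GGKL] proved the explicit form of the rate function. They wrote the Gibbs measure in separated variables, and showed that integrating out the angles gives each eigenvalue a volume determined by the logarithmic potential of the others. On the dynamical side, Aggarwal [A1, A2] proved the scattering relation and the law of large numbers for quasi-particles. Aggarwal and Nicoletti then obtained the Gaussian fluctuations [AN1] and the hydrodynamic limit [AN2].

These dynamical results concern typical behaviour. The next question is that of the *full counting statistics*: how likely is it that a particle moves, or a current flows, at an atypical rate during a long time $t$? The physics literature predicts exponential decay in $t$, at a rate determined by Euler-scale hydrodynamics [DM, MBHD]. Ballistic macroscopic fluctuation theory [DPSY] attributes the whole cost to the initial state, and [KUSD] evaluates it through a mapping to point particles. Large deviations have been obtained for the box-ball automaton [KMP, OSS]. To our knowledge, no such result has been proved for the Toda chain.

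In this article we prove the LDP and identify its rate function. From [GGKL] we take the idea of deriving large deviations from the Gibbs measure written in separated variables. Here the conjugate variables must be kept, since they carry the dynamics. We also need a precision $e^{o(t)}$ in a chain much longer than $t$. We reach it by an exact recentring of the separated variables in the middle of the chain.

### 1.1 Background

The equations of motion are
$$\dot q_j=p_j,\qquad \dot p_j=e^{q_{j-1}-q_j}-e^{q_j-q_{j+1}}.$$
Set $b_j=p_j$ and $a_j=e^{(q_j-q_{j+1})/2}$. The Lax matrix $L$ is symmetric and tridiagonal, with $L_{jj}=b_j$ and $L_{j,j+1}=a_j$. The *open chain* on an interval is obtained by setting to zero the two bonds that leave it.

Consider the open chain on $\{-n,\dots,n-1\}$. Let $\lambda_1,\dots,\lambda_{2n}$ be the eigenvalues of $L$, and let $v_i$ be the first components of the unit eigenvectors. Define $x_i$ by $e^{-x_i}=e^{-q_{-n}}v_i^2$. For a set of indices $S$, put $\Delta(S)=\prod_{i<j\in S}|\lambda_i-\lambda_j|$ and
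$$W(S)=\Delta(S)^2\prod_{i\in S}e^{-x_i},\qquad \tau_m=\sum_{|S|=m}W(S).$$
We use the following classical facts; see [Mo], [Sz, Ch. II], and [DE, §2] for the Jacobian.

- **(T1)** With the eigenvalues in increasing order, $(q,p)\mapsto(\lambda,x)$ is a diffeomorphism onto $\{\lambda_1<\dots<\lambda_{2n}\}\times\mathbb R^{2n}$ that preserves Lebesgue measure. Under the flow, $\lambda_i$ is constant and $x_i(t)=x_i+\lambda_it$.
- **(T2)** With $m=n+j$, one has $e^{-q_j}=\tau_{m+1}/\tau_m=\min_{\mathsf p}\sum_ie^{-x_i}\mathsf p(\lambda_i)^2$. The minimum is over monic polynomials of degree $m$.
- **(T3)** With $m=n+j$, one has $\sum_{l<j}f(L)_{ll}=\sum_i\Pi_{ii}f(\lambda_i)$. Here $\Pi$ is the orthogonal projection of $\mathbb R^{2n}$ onto $\{(e^{-x_i/2}\mathsf p(\lambda_i))_i:\deg\mathsf p<m\}$.

### 1.2 The thermal ensemble

Fix $P>0$. Under $\mathbb P$, the variables $b_j$ and $a_j^2$, $j\in\mathbb Z$, are independent. The $b_j$ are standard Gaussians and the $a_j^2$ are Gamma variables of shape $P$ and unit scale. This is thermal equilibrium at unit temperature and pressure $P$. Any inverse temperature $\beta$ reduces to this case through the symmetry $q_j(t)\mapsto q_j(t/\sqrt\beta)+j\log\beta$.

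Fix $\xi\in\mathbb R$ and let $k=\lfloor\xi t\rfloor$. For an open chain, define
$$\mathsf D_t=\frac{q_k(t)-q_0(0)}t,\qquad \mathsf Q_t(f)=\frac1t\Big(\sum_{j<k}f(L(t))_{jj}-\sum_{j<0}f(L(0))_{jj}\Big).$$
The Lax equation gives the local expression
$$t\,\mathsf Q_t(f)=\sum_{0\le j<k}f(L(0))_{jj}-\int_0^ta_{k-1}(s)\,f(L(s))_{k-1,k}\,ds,\tag{1.1}$$
where for $k<0$ the sum means $-\sum_{k\le j<0}$. Thus $-\mathsf Q_t(f)$ is the mean current of the charge $\operatorname{tr}f(L)$ across the ray. The choice $f(\lambda)=\lambda$ gives momentum, and $\mathsf E_t:=\mathsf Q_t(\lambda^2/2)$ corresponds to energy.

For the infinite chain, these quantities are defined as limits over open chains on growing intervals. The limits exist almost surely (Appendix A) and give the usual infinite-volume dynamics [LLL, A1].

Write $U_g(\lambda)=\int\log|\lambda-\mu|\,g(\mu)\,d\mu$, and let
$$\rho(\lambda)=\frac{\Gamma(P)}{\sqrt{2\pi}}\,e^{-\lambda^2/2}\,\Big|\int_0^\infty s^{P-1}e^{-s^2/2+i\lambda s}\,ds\Big|^{-2}.$$
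This function is even and positive, has mass $P$, and satisfies $\log\rho=-\lambda^2/2+2U_\rho+\text{const}$. In particular $\rho(\lambda)\le C(1+|\lambda|)^{2P}e^{-\lambda^2/2}$.

Let $\mathsf B_n$ be the probability measure on $\mathbb R^n$ with density proportional to $\prod_ie^{-\lambda_i^2/2}\prod_{i<j}|\lambda_i-\lambda_j|^{2P/n}$. Its empirical measure satisfies an LDP at speed $n$, with a good rate function whose unique zero is $\rho/P$ [ABG, DS, GZ, GM]. We use only the following consequence.

- **(T4)** For $g$ bounded and continuous and $\eta>0$, there is $c>0$ such that $\mathsf B_n\big(|\frac Pn\sum_ig(\lambda_i)-\int g\rho|>\eta\big)\le e^{-cn}$ for large $n$.

### 1.3 Statement of the result

Let $\mathcal N_\xi$ be the set of real functions $N$ with $\int(1+\lambda^2)|N|<\infty$ and $\int N=\xi$. For $D\in\mathbb R$ and $N\in\mathcal N_\xi$, set
$$X(\lambda)=D-\lambda+2U_N(\lambda),\qquad J(D,N)=\int_{\mathbb R}\Phi\big(N(\lambda),\rho(\lambda)X(\lambda)\big)\,d\lambda,$$
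where
$$\Phi(u,v)=\begin{cases}|u|\log(u/v)-|u|+|v|&\text{if }uv>0,\\ |v|&\text{if }u=0,\\ +\infty&\text{otherwise.}\end{cases}$$

Fix Lipschitz functions $f_1,\dots,f_d$ and let
$$Z_t=\big(\mathsf D_t,\mathsf Q_t(f_1),\dots,\mathsf Q_t(f_d),\mathsf E_t\big).$$
We say that $(D,N,e)\in\mathbb R\times\mathcal N_\xi\times\mathbb R$ *represents* the point
$$z=\Big(D,\int f_1N,\dots,\int f_dN,\ e+\tfrac12\int\lambda^2N\Big).$$

**Theorem 1.1.** *For every $P>0$ and $\xi\in\mathbb R$, the law of $Z_t$ under $\mathbb P$ satisfies an LDP at speed $t$ with the good rate function*
$$I(z)=\inf\{J(D,N)+|e|:\ (D,N,e)\text{ represents }z\}.$$
*That is, for open $O$ and closed $F$,*
$$\liminf_{t\to\infty}\tfrac1t\log\mathbb P(Z_t\in O)\ge-\inf_OI,\qquad\limsup_{t\to\infty}\tfrac1t\log\mathbb P(Z_t\in F)\le-\inf_FI.$$
*The infimum defining $I(z)$ is attained whenever it is finite.*

**Corollary 1.2 (Tagged particle).** *The velocity $(q_0(t)-q_0(0))/t$ satisfies an LDP at speed $t$ with the good rate function $I_{\rm tag}(D)=\min_{N\in\mathcal N_0}J(D,N)$. This function is even, vanishes only at $0$, and satisfies*
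$$I_{\rm tag}(D)\le\int|D-\lambda|\rho(\lambda)\,d\lambda,\qquad\lim_{|D|\to\infty}\frac{I_{\rm tag}(D)}{|D|}=P.$$

**Remark.** Take $\xi=1$, drop the term $-\lambda$ from $X$, and suppose that $N,X\ge0$. By the equation for $\rho$, the functional $J$ then becomes the static rate function of [GGKL], with potential $\lambda^2/2$ and stretch $D$, up to a function of $D$ alone. The dynamics appears through the term $-\lambda$ and the changes of sign. We do not treat other generalised Gibbs ensembles, nor charges growing faster than the energy.

### 1.4 Heuristics

Attach to each quasi-particle a phase $y$, which is its position corrected by its scattering shifts. One expects the points $(\lambda,y)$ to be Poisson with intensity $\rho(\lambda)\,d\lambda\,dy$, those with $y<0$ lying to the left of site $0$.

Suppose that a net number $tN(\lambda)\,d\lambda$ of quasi-particles cross the ray from right to left, and that $\mathsf D_t=D$. A quasi-particle then ends on the left exactly when $y<tX(\lambda)$. The ones that cross are therefore those with phase between $0$ and $tX(\lambda)$. Finding $t|N|$ points where $t\rho|X|$ are expected costs $t\,\Phi(N,\rho X)$. The term $|e|$ is the cost of one quasi-particle of energy $t|e|$.

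To make this rigorous, we replace the infinite chain by a finite one. From now on
$$n=\lceil t^{13}\rceil,\qquad\gamma=P/n.$$
Let $\mathbb P_n$ be the law of the open chain on $\{-n,\dots,n-1\}$ defined like $\mathbb P$, except that $a_j^2$ has shape $P_j=P(1-|j+1|/n)$. This consists of two Dumitriu–Edelman matrices [DE] placed back to back. Appendix A shows that it suffices to prove Theorem 1.1 under $\mathbb P_n$. We do so in three steps.

**Proposition 1.3 (Lower bound on balls).** *If $(D,N,e)$ represents $z$, then for every ball $\mathcal B$ centred at $z$,*
$$\liminf_{t\to\infty}\tfrac1t\log\mathbb P_n(Z_t\in\mathcal B)\ge-J(D,N)-|e|.$$

**Proposition 1.4 (Upper bound on balls).** *Let $\ell\ge0$. Suppose that $J(D,N)+|e|>\ell$ for every triple representing $z$. Then some ball $\mathcal B$ centred at $z$ satisfies*
$$\limsup_{t\to\infty}\tfrac1t\log\mathbb P_n(Z_t\in\mathcal B)<-\ell.$$

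**Proposition 1.5 (Exponential tightness).** *For every $\ell\ge0$ there is $K$ such that*
$$\limsup_{t\to\infty}\tfrac1t\log\mathbb P_n(|Z_t|>K)\le-\ell.$$

These propositions give the two bounds of Theorem 1.1 [DZ, §1.2]. Comparing Proposition 1.3 with the other two shows that $I$ is lower semicontinuous and has bounded level sets. Taking $\ell=I(z)$ in Proposition 1.4 shows that the infimum is attained.

Throughout, $C$ and $c$ are positive constants independent of $t$, and $t$ is large. We write $\log^\pm=\max(\pm\log,0)$.

## 2 The Gibbs measure in separated variables

### 2.1 The largest term of the tau function

Given a set of indices $S$, define the *phases relative to $S$* by
$$y_i=x_i-2\sum_{j\in S\setminus\{i\}}\log|\lambda_i-\lambda_j|.\tag{2.1}$$
For $A$ disjoint from $S$ and $B\subset S$, expanding $\log W$ gives
$$\frac{W((S\cup A)\setminus B)}{W(S)}=\mathcal C(A,B)^2\exp\Big(-\sum_Ay_i+\sum_By_i\Big),\qquad\mathcal C(A,B)=\frac{\Delta(A)\Delta(B)}{\prod_{i\in A,\,j\in B}|\lambda_i-\lambda_j|}.\tag{2.2}$$

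If $|A|\ge|B|$, then $\mathcal C(A,B)$ is the modulus of a Cauchy–Vandermonde determinant. Its rows are indexed by $i\in A$. Its columns are $(\lambda_i-\lambda_j)^{-1}$ for $j\in B$, and $\lambda_i^l$ for $0\le l<|A|-|B|$. The case $|A|<|B|$ is symmetric. So if all spacings between eigenvalues are at least $d_0\le1$, expanding the determinant yields
$$\mathcal C(A,B)\le(2n/d_0)^{\max(|A|,|B|)}\prod_{i\in A\cup B}(1+|\lambda_i|)^{\left||A|-|B|\right|}.\tag{2.3}$$

Replacing a tau function by its largest term goes back to Lax and Levermore [LL]; see [DMc] for the Toda chain. We need a version with only polynomial losses. It is an instance of the maximal-volume principle of interpolation theory [GT].

**Lemma 2.1.** *Let $0<m<2n$ and $\max_i|\lambda_i|\le t$. Let $S$ maximise $W$ among sets of $m$ elements, and put $y_*=\min_{i\notin S}y_i$. Then:*

1. *$y_j\le y_*+2\log(2t)$ for $j\in S$;*
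2. *$|q_{m-n}-y_*|\le\log(2n)$;*
3. *for every $i$,*
$$|\Pi_{ii}-\mathbf 1_S(i)|\le(2t)^4\sum_{j\ne i}\frac{e^{-|y_i-y_*|-|y_j-y_*|}}{(\lambda_i-\lambda_j)^2}.$$

*Proof.* Let $\mathsf l_j$, $j\in S$, be the Lagrange polynomials with nodes $(\lambda_j)_{j\in S}$. For $i\notin S$, put $G_{ij}=e^{(x_j-x_i)/2}\mathsf l_j(\lambda_i)$. By (2.1), (2.2) and maximality,
$$G_{ij}^2=\frac{e^{y_j-y_i}}{(\lambda_i-\lambda_j)^2}\le1.$$
This gives (1).

Let $\mathsf p_S=\prod_{j\in S}(\lambda-\lambda_j)$. Testing (T2) with $\mathsf p_S$ gives $e^{-q_{m-n}}\le\sum_{i\notin S}e^{-y_i}\le2ne^{-y_*}$. Conversely, any monic $\mathsf p$ of degree $m$ satisfies $\mathsf p_S=\mathsf p-\sum_j\mathsf p(\lambda_j)\mathsf l_j$. Since $|G_{ij}|\le1$, we get for $i\notin S$
$$e^{-y_i/2}\le\sum_{j\in S\cup\{i\}}e^{-x_j/2}|\mathsf p(\lambda_j)|.$$
The Cauchy–Schwarz inequality completes the proof of (2).

The range of $\Pi$ is the graph of $G$ over $\mathbb R^S$, and its kernel is the graph of $-G^{\mathsf T}$. Hence $\Pi_{ii}\le\sum_jG_{ij}^2$ for $i\notin S$, and $1-\Pi_{jj}\le\sum_iG_{ij}^2$ for $j\in S$. Together with (1), this gives (3). ∎

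### 2.2 Exact representation

Split the $2n$ indices into fixed sets $S_-$ and $S_+$, each of size $n$. A *configuration* is a family $(\lambda_i,y_i)$ with distinct $\lambda_i$. It determines a state of the chain through (2.1) with $S=S_-$.

We call a configuration *admissible*, and denote this event by $\mathcal A$, if $S_-$ maximises $W$ among sets of $n$ elements and $0\le\min_{S_+}y_i\le1$.

Let $\mathsf M$ be the following $\sigma$-finite measure on configurations. The eigenvalues indexed by $S_+$ and by $S_-$ are two independent samples of $\mathsf B_n$. The phases carry the measure
$$\prod_{i\in S_+}\gamma e^{-\gamma y_i}dy_i\prod_{i\in S_-}\gamma e^{\gamma y_i}dy_i\quad\text{on }\mathbb R^{2n}.$$

**Proposition 2.2.** *For every event $E$ invariant under a common translation of the $q_j$,*
$$C^{-1}\mathsf M(E\cap\mathcal A)\le\mathbb P_n(E)\le C\,\mathsf M(E\cap\mathcal A).$$

*Proof.* By (T2), the sequence $\log a_j^2$ is the second difference of $\log\tau_m$. Summation by parts gives $\prod_ja_j^{2P_j}=(\tau_0\tau_{2n}/\tau_n^2)^\gamma$. Thus $\mathbb P_n$ is the quotient by translations of
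$$\mathcal Z^{-1}e^{-\sum\lambda_i^2/2}\Big(\frac{\tau_0\tau_{2n}}{\tau_n^2}\Big)^\gamma dq\,dp,\qquad\mathcal Z=(2\pi)^n\,\Gamma(P)\prod_{j=1}^{n-1}\Gamma(j\gamma)^2.$$

By (T1), $dq\,dp=d\lambda\,dx$. Decompose the phase space according to the maximising set, which is almost everywhere unique. Relabel that set as $S_-$, which produces a factor $1/n!^2$. The change of variables $x\mapsto y$ has unit Jacobian. A translation of the $q_j$ translates all phases equally, so the quotient is realised by imposing $0\le\min_{S_+}y_i\le1$.

Now apply (2.2) with $(A,B)=(S_+,\emptyset)$ and with $(A,B)=(\emptyset,S_-)$:
$$\frac{\tau_0\tau_{2n}}{\tau_n^2}=\Big(\frac{W(S_-)}{\tau_n}\Big)^2\Delta(S_+)^2\Delta(S_-)^2\exp\Big(-\sum_{S_+}y_i+\sum_{S_-}y_i\Big).$$
By Mehta's integral, the normalising constant of $\mathsf B_n$ is $(2\pi)^{n/2}\prod_{j\le n}\Gamma(1+j\gamma)/\Gamma(1+\gamma)$. Collecting constants, we obtain the identity
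$$\mathbb P_n(E)=\frac{\Gamma(P)}{\Gamma(1+\gamma)^{2n}}\int_{E\cap\mathcal A}\Big(\frac{W(S_-)}{\tau_n}\Big)^{2\gamma}d\mathsf M.$$
The prefactor has a positive limit. Since $W(S_-)\le\tau_n\le4^nW(S_-)$ on $\mathcal A$, the integrand lies in $[16^{-P},1]$. ∎

Restrict $\mathsf M$ to the set where $y_i\ge0$ on $S_+$ and $y_i\le y_0$ on $S_-$. The result is $e^{Py_0}$ times a probability measure, under which the phases are independent exponential variables, reflected and shifted on $S_-$. We call this probability measure $\mathbb Q_{\rm up}$ when $y_0=1+2\log(2t)$, and $\mathbb Q_{\rm low}$ when $y_0=-9\log n$.

Under $\mathbb P_n$, we have $\|L\|\le t$ outside an event of probability $e^{-ct^2}$. Proposition 2.2 and Lemma 2.1(1) therefore give
$$t^{-C}\,\mathbb Q_{\rm low}(E\cap\mathcal A)\le\mathbb P_n(E)\le t^C\,\mathbb Q_{\rm up}(E\cap\mathcal A)+e^{-ct^2}.\tag{2.4}$$

### 2.3 Estimates on the reference measures

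Let $\mathbb Q$ be $\mathbb Q_{\rm up}$ or $\mathbb Q_{\rm low}$, and set $u_i=y_i/t$.

**Lemma 2.3.** *Given all the other points, $\lambda_i$ and $u_i$ are independent. The density of $u_i$ is at most $Pt/n$, and the density of $\lambda_i$ is at most*
$$\bar\rho(\lambda)=C(1+|\lambda|)^{2P}e^{-\lambda^2/2}.$$
*If all other eigenvalues have modulus at most $|\lambda|-1$, the latter density at $\lambda$ is at least $c(1+|\lambda|)^{-2P}e^{-\lambda^2/2}$.*

*Proof.* The conditional density of $\lambda_i$ is proportional to $e^{-\lambda^2/2}\prod_j|\lambda-\lambda_j|^{2\gamma}$, a product over $n-1$ indices. Its normalising constant is comparable to $\prod_j(1+|\lambda_j|)^{2\gamma}$. The upper bound on this constant follows from $|\lambda-\mu|\le(1+|\lambda|)(1+|\mu|)$. The lower bound follows from Jensen's inequality, because $\mathbb E\log|G-\mu|\ge\log(1+|\mu|)-C$ for a standard Gaussian $G$. Both claims on $\lambda_i$ follow, and the claims on $u_i$ are immediate. ∎

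Integrating one point at a time, we obtain for $\phi\ge0$
$$\mathbb Q\Big[\prod_i\big(1+\phi(\lambda_i,u_i)\big)\Big]\le\exp\Big(2Pt\iint\phi\,\bar\rho\,d\lambda\,du\Big).\tag{2.5}$$
This bound also holds conditionally on any points omitted from the product.

The lower bound will require a mild conditioning. By a *marking* we mean an event $\mathcal E_t$ with $\mathbb Q(\mathcal E_t)\ge e^{-Ct}$, defined by two requirements:

- one or two fixed *marked* points lie in prescribed boxes, whose ranges of $\lambda$ are at distance at least $1$ from each other;
- all spacings between eigenvalues are at least $n^{-3}$.

By Lemma 2.3, the second requirement has conditional probability at least $1/2$ given the first.

For $K>0$ and $0<\varsigma<1$, define
$$\Omega_t=\frac1t\sum_i\delta_{(\lambda_i,u_i)},\qquad\Xi_t^{K,\varsigma}=\frac1t\sum_{|\lambda_i|>K}\Big(\frac{1-\varsigma}2\lambda_i^2-\varsigma|u_i|\Big)_+,$$
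where marked points are omitted from $\Xi_t$. We give the Radon measures on $\mathbb R^2$ the vague topology. For $\Omega=\omega\,d\lambda\,du$, let
$$H(\Omega)=\iint\Big(\omega\log\frac\omega\rho-\omega+\rho\Big)d\lambda\,du,$$
and set $H(\Omega)=\infty$ if $\Omega$ has no density.

**Lemma 2.4.** *The following hold under $\mathbb Q$, and under $\mathbb Q$ conditioned on a marking.*

1. *$\Omega_t$ satisfies an LDP at speed $t$ with the good rate function $H$.*
2. *Let $H(\Omega)<\infty$, $0<\varsigma<1$ and $\eta>0$. There are $K$ and a neighbourhood $O$ of $\Omega$ such that, for $h\ge0$, the event $\{\Omega_t\in O,\ \Xi_t^{K,\varsigma}\ge h\}$ has probability at most $e^{-t(H(\Omega)+h-\eta)}$.*

*Proof.* Let $\phi\in C_c(\mathbb R^2)$ and $\Lambda(\phi)=\iint(e^\phi-1)\rho\,d\lambda\,du$. Given the eigenvalues, the phases are independent. Hence, uniformly in the eigenvalues,
$$\frac1t\log\mathbb Q\big[e^{t\Omega_t(\phi)}\,\big|\,\lambda\big]=\gamma\sum_\pm\sum_{i\in S_\pm}\int_{\mathbb R_\pm}\big(e^{\phi(\lambda_i,u)}-1\big)du+o(1).$$
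Marked points affect only the error term. The right-hand side is bounded. By (T4), it is arbitrarily close to $\Lambda(\phi)$ outside an event of probability $e^{-cn}$, and a marking multiplies this probability by at most $e^{Ct}$.

The scaled log-Laplace transform of $\Omega_t$ thus converges to $\Lambda$, which is finite and Gateaux differentiable. The resulting bounds on the masses of compact sets give exponential tightness. The abstract Gärtner–Ellis theorem [DZ, Cor. 4.6.14] now yields (1), since the Legendre transform of $\Lambda$ is $H$.

For (2), choose $\phi$ with $\Omega(\phi)-\Lambda(\phi)>H(\Omega)-\eta/4$, and take $K$ beyond its support. Given the eigenvalues, $\Omega_t(\phi)$ and $\Xi_t$ are independent. By (2.5), in both settings the expectation of $e^{t\Xi_t}$ is at most
$$2\exp\Big(\frac{Ct}\varsigma\int_{|\lambda|>K}(1+|\lambda|)^{2P}e^{-\varsigma\lambda^2/2}d\lambda\Big).$$
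This is at most $e^{\eta t/8}$ for large $K$. The exceptional event of (T4) is negligible by Hölder's inequality, because $e^{pt\Xi_t}$ has expectation at most $e^{Ct}$ when $p(1-\varsigma)<1$.

Therefore $e^{t\Omega_t(\phi)+t\Xi_t}$ has expectation at most $e^{t(\Lambda(\phi)+\eta/4)}$. Apply Markov's inequality with $O=\{\Omega':\Omega'(\phi)>\Omega(\phi)-\eta/4\}$. ∎

The next lemma is proved in Appendix B.

**Lemma 2.5.** *Let $\ell\ge1$. There are constants $C_r,\epsilon_r>0$ and a function $r(t)\to\infty$ such that, with $\mathbb Q$-probability at least $1-e^{-\ell t}$, the following hold for all integers $1\le r\le r(t)$.*

**(R1)** *$\max_i|\lambda_i|\le t$, and all spacings are at least $e^{-2\ell t}$.*

**(R2)** *For every index $l$ and every set $T$,*
$$\sum_{i\in T}\Big(1+\tfrac14\lambda_i^2+\tfrac12\mathbf 1_{i\ne l}\log^-|\lambda_i-\lambda_l|\Big)\le\frac1r\sum_{i\in T}|u_i|+C_rt.$$

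**(R3)** *For every set $T$ with $\sum_T(1+|u_i|)\le rt$,*
$$\sum_{i\ne j\in T}\log^+\frac{\epsilon_r}{|\lambda_i-\lambda_j|}\le\frac{t^2}r.$$

We call such configurations *$\ell$-regular*.

## 3 The Euler limit of regular configurations

Let $\Omega=\omega\,d\lambda\,du$. We say that $(D,N)\in\mathbb R\times\mathcal N_\xi$ *solves the Euler equation for $\Omega$* if
$$N(\lambda)=\int_0^{X(\lambda)}\omega(\lambda,u)\,du\quad\text{for almost every }\lambda.\tag{3.1}$$
The integral is oriented, so it is nonpositive where $X<0$.

By (T3), we can write $\mathsf Q_t(f)=t^{-1}\sum_i\chi_if(\lambda_i)$. Here $\chi_i\in[-1,1]$ is the value of $\Pi_{ii}$ at time $t$ with $m=n+k$, minus its value at time $0$ with $m=n$.

**Proposition 3.1.** *Fix $\ell\ge1$ and $\Omega$ with $H(\Omega)<\infty$. There is a constant $C_\Omega$ with the following property. For any sequence $t\to\infty$ of admissible $\ell$-regular configurations with $\Omega_t\to\Omega$, eventually*
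$$|\mathsf D_t|+\frac1t\sum_i|\chi_i|\big(1+\lambda_i^2+|u_i|\big)\le C_\Omega.\tag{3.2}$$
*Along a subsequence, $\mathsf D_t\to D$ and $\mathsf Q_t(f)\to\int fN$ for every Lipschitz $f$, where $(D,N)$ solves (3.1).*

*Proof.* Constants in this proof may depend on $\Omega$ and $\ell$.

Let $S'$ maximise $W$ at time $t$ among sets of $n+k$ elements. Put
$$A=S'\cap S_+,\qquad B=S_-\setminus S',\qquad T=A\cup B,\qquad\sigma=\mathbf 1_A-\mathbf 1_B.$$
At time $t$, the phase of $i$ relative to $S'$ is $y_i+\lambda_it-2\sum_{j\ne i}\sigma_j\log|\lambda_i-\lambda_j|$. Let $tD_t$ be its minimum over $i\notin S'$, and define
$$X_i=D_t-\lambda_i+\frac2t\sum_{j\ne i}\sigma_j\log|\lambda_i-\lambda_j|.$$
The phase minus its minimum is then $t(u_i-X_i)$.

Apply Lemma 2.1 at times $0$ and $t$, and let $\delta=(1+2\log2t)/t$. We obtain $\mathsf D_t=D_t+o(1)$, together with
$$u_i\ge0\text{ on }S_+,\quad u_i\le\delta\text{ on }S_-,\quad u_i\ge X_i\text{ off }S',\quad u_i\le X_i+\delta\text{ on }S',\tag{3.3}$$
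$$|\chi_i-\sigma_i|\le n^C\sum_{j\ne i}\frac{e^{-t|u_i|-t|u_j|}+e^{-t|u_i-X_i|-t|u_j-X_j|}}{(\lambda_i-\lambda_j)^2}.\tag{3.4}$$

Call a set $T'$ *moderate* if $\sum_{T'}(1+\lambda_i^2+|u_i|)\le Ct$. By (R2) with a large $r$, a sufficient condition is
$$\sum_{T'}|u_i|\le C\sum_{T'}(1+|\lambda_i|)+Ct.\tag{3.5}$$

Consider the boxes $(-1,1)\times(1,K)$ and $(-1,1)\times(-K,-1)$. Since $H(\Omega)<\infty$, Jensen's inequality shows that their $\Omega$-masses tend to infinity with $K$. Points in the upper box belong to $S_+$, and points in the lower box belong to $S_-$.

*Step 1: $T$ is moderate.* Choose $K$ so that each box has mass greater than $|\xi|+1$. If $k\ge0$, add to $S_-$ any $k$ points of the upper box. If $k<0$, remove from $S_-$ any $|k|$ points of the lower box. By (2.2) and (R3), the resulting set has weight at time $t$ at least $e^{-Ct^2}$ times that of $S_-$. The same is then true of the maximiser $S'$, so
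$$\sum_i\sigma_i(u_i+\lambda_i)\le\frac2t\log\mathcal C(A,B)+Ct.$$
By (2.3) and (R1), $t^{-1}\log\mathcal C(A,B)\le C\sum_T(1+|\lambda_i|)$. By (3.3), $\sigma_iu_i\ge|u_i|-2\delta$ on $T$. Hence $T$ satisfies (3.5).

*Step 2: $D_t$ is bounded.* We have
$$\big|\log|\lambda_i-\lambda_l|\big|\le\log(1+|\lambda_i|)+\log(1+|\lambda_l|)+\log^-|\lambda_i-\lambda_l|.$$
Sum over $l\in T$, using Step 1, and apply (R2) for each such $l$. For any set $T'$ and any fixed $r$, this gives
$$\sum_{T'}|X_i-D_t|\le C\sum_{T'}(1+|\lambda_i|)+\frac Cr\sum_{T'}|u_i|+CC_rt,\tag{3.6}$$
with $C$ independent of $r$.

Enlarge $K$ so that each box contains $\lfloor t\rfloor$ points outside $T$. By (3.3), these points satisfy $X_i\le K$ in the upper box and $X_i\ge-K-1$ in the lower box. Applying (3.6) to these two sets gives $|D_t|\le C$.

*Step 3: proof of (3.2).* Let $T^*=\{i:|u_i|\le2|X_i|+16\ell\}$. This set contains $T$ by (3.3). Step 2 and (3.6) with a large $r$ show that it satisfies (3.5), so it is moderate.

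For $j\notin T^*$ we have $|u_j-X_j|\ge|u_j|/2$ and $|u_j|\ge16\ell$. By (R1), every term of the sum in (3.4) that involves $j$ is at most $2e^{-t|u_j|/4}$. Indices outside $T^*$ therefore contribute $o(1)$ to (3.2), which proves it.

*Step 4: the Euler equation.* Pass to a subsequence along which $D_t\to D$ and the empirical measures of $A$ and $B$, normalised by $1/t$, converge weakly to $\Omega^A$ and $\Omega^B$. Both limits are dominated by $\Omega$. The $\lambda$-marginal of $\Omega^A-\Omega^B$ thus has a density $N$. It belongs to $\mathcal N_\xi$ by Step 1 and because $|A|-|B|=k$.

Define $X^\epsilon$ like $X$, with the kernel $\log\max(|\lambda-\mu|,\epsilon)$. It is continuous, and $X^\epsilon\to X$ almost everywhere as $\epsilon\to0$. For fixed $\epsilon$, its discrete analogue converges to $X^\epsilon$ locally uniformly.

Let $\mathcal W\subset\mathbb R^2$ be bounded and open. Apply (R3) to the union of $T$ with the points of $\mathcal W$. This gives
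$$\lim_{\epsilon\to0}\limsup_{t\to\infty}\frac1t\sum_{(\lambda_i,u_i)\in\mathcal W}|X_i-X^\epsilon(\lambda_i)|=0.\tag{3.7}$$

Points of $A$ satisfy $u_i\le X_i+\delta$. By (3.7) and the portmanteau theorem, $\Omega^A(\mathcal W\cap\{u>X^\epsilon+\eta\})\to0$ as $\epsilon\to0$, for each $\eta>0$. Fatou's lemma then shows that $\Omega^A$ is carried by $\{0\le u\le X\}$.

Points outside $A$ with $u_i>\delta$ satisfy $u_i\ge X_i$. The same argument shows that $\Omega-\Omega^A$ does not charge $\{0<u<X\}$. Since $\Omega$ does not charge graphs, $\Omega^A$ is the restriction of $\Omega$ to $\{0<u<X\}$. In the same way, $\Omega^B$ is its restriction to $\{X<u<0\}$. This is (3.1).

*Step 5: the charges.* We claim that $\sum_i|\chi_i-\sigma_i|=o(t)$. By Step 3, we may restrict both indices in (3.4) to $T^*$.

Fix $\eta>0$. By (R3), only $o(t)$ eigenvalues indexed by $T^*$ lie within $e^{-\eta t/4}$ of another one. For the remaining indices, (3.4) is exponentially small unless $|u_i|\le\eta$ or $|u_i-X_i|\le\eta$.

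Since $T^*$ is moderate, the number of its points outside $\mathcal W$ is an arbitrarily small multiple of $t$ when $\mathcal W$ is large. Inside $\mathcal W$, by (3.7), the number of exceptional points is at most
$$t\,\Omega\big(\overline{\mathcal W}\cap\{|u|\le\eta\text{ or }|u-X|\le2\eta\}\big)+o(t).$$
This mass tends to zero with $\eta$, which proves the claim.

The second moments are bounded by Step 3. The Cauchy–Schwarz inequality therefore gives $\mathsf Q_t(f)=t^{-1}\sum_i\sigma_if(\lambda_i)+o(1)\to\int fN$ for Lipschitz $f$. ∎

Energy can escape to large $|\lambda|$. Suppose that, along the subsequence of Proposition 3.1, $\mathsf E_t\to\frac12\int\lambda^2N+e$. Then for all $K$ and $\varsigma$,
$$(1-\varsigma)|e|\le\liminf_{t\to\infty}\Xi_t^{K,\varsigma}+\varsigma C_\Omega.\tag{3.8}$$
To see this, take $K'\ge K$ and split $\lambda^2$ into the Lipschitz function $\min(\lambda^2,K'^2)$ and a remainder. By (3.2) and $|\chi_i|\le1$, the remainder contributes at most
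$$\frac1t\sum_{|\lambda_i|>K}|\chi_i|\frac{\lambda_i^2}2\le\frac{\Xi_t^{K,\varsigma}+\varsigma C_\Omega}{1-\varsigma}.$$
Let $t\to\infty$, then $K'\to\infty$. In the presence of marked points, the same argument applies after their contribution is subtracted from $\mathsf E_t$.

## 4 Lower bound on balls

We prove Proposition 1.3, assuming as we may that $J=J(D,N)<\infty$. By Lemma 6.1(3) below, there is $\Omega$ with $H(\Omega)=J$ for which $(D,N)$ is the only solution of (3.1). We work under $\mathbb Q_{\rm low}$.

Mark one index of $S_+$ and require $|\lambda_i|\le1$ and $y_i\le1$ for it. If $e\ne0$, mark a second index $*$, taken in $S_+$ if $e>0$ and in $S_-$ if $e<0$. Require
$$-\operatorname{sgn}(e)\lambda_*\in\big[\sqrt{2|e|t},\sqrt{2|e|t}+1\big],\qquad\operatorname{sgn}(e)\,u_*\in[1,2].$$
Let $\mathcal E_t$ be the corresponding marking. By Lemma 2.3,
$$\mathbb Q_{\rm low}(\mathcal E_t)\ge e^{-|e|t-o(t)}.\tag{4.1}$$

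Every configuration in $\mathcal E_t$ is admissible. Indeed, for $|A|=|B|=p\ge1$, (2.3) bounds the ratio (2.2) by $(2n^4)^{2p}n^{-9p}<1$.

Let $\mathbb Q^*=\mathbb Q_{\rm low}(\,\cdot\mid\mathcal E_t)$ and $\ell=J+|e|+1$. By Lemma 2.5 and (4.1), configurations that are not $\ell$-regular have $\mathbb Q^*$-probability at most $e^{-t(J+1-o(1))}$.

Fix $\eta>0$, and choose $\varsigma\le1/2$ with $\varsigma C_\Omega\le\eta$. Lemma 2.4(2) gives $K$ such that, for every sufficiently small neighbourhood $O$ of $\Omega$,
$$\mathbb Q^*\big(\Omega_t\in O,\ \Xi_t^{K,\varsigma}\ge\eta\big)\le e^{-t(J+\eta/2)}.$$
On the other hand, $\mathbb Q^*(\Omega_t\in O)\ge e^{-t(J+o(1))}$ by Lemma 2.4(1). Hence
$$\mathbb Q^*\big(\Omega_t\in O,\ \ell\text{-regular},\ \Xi_t^{K,\varsigma}<\eta\big)\ge e^{-t(J+o(1))}.\tag{4.2}$$

Consider a sequence of regular configurations in $\mathcal E_t$ with $\Omega_t\to\Omega$ and $\Xi_t^{K,\varsigma}<\eta$. By Proposition 3.1 and uniqueness, all coordinates of $Z_t$ except the last converge to those of $z$.

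For the last coordinate, suppose first that $e\ne0$. The spacing condition and Step 1 above give $X_*=-\lambda_*+O(\log t)$, so $\operatorname{sgn}(e)X_*\to\infty$. Then (3.3) gives $\sigma_*=\operatorname{sgn}(e)$, and (3.4) gives $\chi_*-\sigma_*\to0$. The point $*$ therefore contributes $e+o(1)$ to $\mathsf E_t$. Whatever the value of $e$, (3.8) shows that the remaining points contribute $\frac12\int\lambda^2N$, up to an error at most $4\eta+o(1)$.

Thus $\limsup|Z_t-z|\le4\eta$ along every such sequence. If $O$ is small enough and $t$ is large, the event in (4.2) consequently implies $|Z_t-z|\le5\eta$ on $\mathcal E_t$. Combining (2.4), (4.1) and (4.2) proves Proposition 1.3. ∎

## 5 Upper bound on balls and exponential tightness

We work under $\mathbb Q_{\rm up}$. Let $\mathcal G_t$ be the event that the configuration is admissible and $(\ell+1)$-regular. By (2.4) and Lemma 2.5, it is enough to bound probabilities on $\mathcal G_t$.

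*Proof of Proposition 1.4.* We claim that for each $\Omega$ with $H(\Omega)\le\ell+1$, there are a neighbourhood $O$ of $\Omega$ and a ball $\mathcal B$ centred at $z$ such that
$$\limsup_{t\to\infty}\tfrac1t\log\mathbb Q_{\rm up}\big(\mathcal G_t,\ \Omega_t\in O,\ Z_t\in\mathcal B\big)<-\ell.\tag{5.1}$$

Suppose first that no sequence of configurations in $\mathcal G_t$ satisfies $(\Omega_t,Z_t)\to(\Omega,z)$. Then the event in (5.1) is eventually empty for suitable $O$ and $\mathcal B$.

Otherwise, Proposition 3.1 provides a triple $(D,N,e)$ that represents $z$, with $(D,N)$ solving (3.1). By Lemma 6.1(2), $N$, and hence $e$, do not depend on the sequence. The same lemma gives
$$H(\Omega)+|e|\ge J(D,N)+|e|>\ell.$$
Choose $\eta>0$ with $H(\Omega)+|e|-2\eta>\ell$, and then $\varsigma$ with $\varsigma(|e|+C_\Omega)<\eta$. Take $K$ and $O$ from Lemma 2.4(2).

By (3.8), every such sequence has $\liminf\Xi_t^{K,\varsigma}>|e|-\eta$. After shrinking $O$ and choosing $\mathcal B$ small, we therefore have $\Xi_t^{K,\varsigma}\ge|e|-\eta$ on the event in (5.1), for large $t$. Lemma 2.4(2) bounds its probability by $e^{-t(H(\Omega)+|e|-2\eta)}$, which proves the claim.

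The set $\{H\le\ell+1\}$ is compact. Cover it by finitely many of the open neighbourhoods $O$, and take the smallest of the corresponding balls. By Lemma 2.4(1), $\Omega_t$ lies outside their union with probability at most $e^{-t(\ell+1-o(1))}$. ∎

*Proof of Proposition 1.5.* By (3.2), each $\Omega$ with $H(\Omega)\le\ell+1$ has a neighbourhood $O$ such that $Z_t$ is bounded on $\mathcal G_t\cap\{\Omega_t\in O\}$, uniformly for large $t$. The same finite covering argument gives the result. ∎

Together with Lemma 6.1 and the appendices, this completes the proof of Theorem 1.1.

## 6 Study of the rate function

We first record the positivity of the logarithmic energy. Let $g$ be integrable with $\int g=0$, and suppose that $\iint\big|\log|\lambda-\mu|\,g(\lambda)g(\mu)\big|<\infty$. Then
$$\int gU_g\le0,\quad\text{with equality only if }g=0.\tag{6.1}$$
Indeed, $\log|x|=\frac12\int_0^\infty(e^{-s}-e^{-sx^2})\,ds/s$, and the integrand has constant sign in $s$. Fubini's theorem applies, and Gaussian kernels are strictly positive definite.

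**Lemma 6.1.**

1. *If $J(D,N)<\infty$, then $\int\big|\log|\lambda-\mu|\big|\,|N(\mu)|\,d\mu\le C\log(2+|\lambda|)$.*
2. *If $H(\Omega)<\infty$ and $(D,N)$ solves (3.1), then $J(D,N)\le H(\Omega)$. Any two solutions have the same $N$.*
3. *If $J(D,N)<\infty$, there is $\Omega$ with $H(\Omega)=J(D,N)$ for which $(D,N)$ is the only solution of (3.1).*

*Proof.* (1) Minkowski's inequality gives $\rho X\in L^2$. For $u,v>0$,
$$\Phi(u,v)\ge\tfrac12u\log u+\tfrac12u\log(u/v^2)-u\ge\tfrac12u\log u-\tfrac12v^2-u.$$
Hence $\int|N|\log^+|N|<\infty$. Young's inequality gives
$$\tfrac12|N(\mu)|\log^-|\lambda-\mu|\le|N(\mu)|\log^+|N(\mu)|+|\lambda-\mu|^{-1/2}\mathbf 1_{|\lambda-\mu|<1}.$$
This bounds the singular part of the integral uniformly in $\lambda$. The remaining part is at most $C\log(2+|\lambda|)$.

(2) The integrand of $H$ is nonnegative and convex in $\omega$. For each $\lambda$, apply Jensen's inequality on the segment between $0$ and $X(\lambda)$. This gives $J\le H$.

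Let $(D',N')$ be a second solution and put $g=N-N'$. The right-hand side of (3.1) is nondecreasing in $X$, so $g\,(X-X')\ge0$. Since $\int g=0$, we obtain $2\int gU_g=\int g\,(X-X')\ge0$. By (1) and (6.1), $g=0$.

(3) Let $\omega=N/X$ for $u$ between $0$ and $X(\lambda)$, and $\omega=\rho$ elsewhere. Then $H(\Omega)=J(D,N)$, and (3.1) holds. By (2), any other solution has the form $(D',N)$, so that $X'=X+D'-D$.

By (1), $X\to\pm\infty$ as $\lambda\to\mp\infty$. If $D'>D$, the right-hand side of (3.1) strictly increases on $\{X>0\}$. If $D'<D$, it strictly decreases on $\{X<0\}$. Both sets have positive measure, so $D'=D$. ∎

*Proof of Corollary 1.2.* The LDP follows from Theorem 1.1 with $\xi=0$, by contraction. The symmetry $(D,N(\lambda))\mapsto(-D,-N(-\lambda))$ preserves $J$, so $I_{\rm tag}$ is even. A pair with $J=0$ solves (3.1) for $\omega=\rho$, and is unique by Lemma 6.1(3). Hence the only zero of $I_{\rm tag}$ is $D=0$. The choice $N=0$ gives the stated upper bound.

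It remains to bound $J=J(D,N)$ from below as $|D|\to\infty$, when $J\le P|D|+C$. We use the inequality
$$\Phi(u,v)\ge s|u|-(e^s-1)|v|,\qquad s\in\mathbb R.\tag{6.2}$$

Since $N$ and $X$ have the same sign, (6.1) gives $\int|N||X|=\int NX\le\int|\lambda||N|$. Take $s=(\lambda^2/4+r-|X|)_+$ in (6.2), with $r>2$. Then $(e^s-1)\rho|X|\le\rho\,e^{\lambda^2/4+r}$, and therefore
$$\int\big(\tfrac18\lambda^2+r-2\big)|N|\le J+C_r.$$
As $r$ is arbitrary, $\int|N|=o(|D|)$. By the Cauchy–Schwarz inequality, $\int|\lambda||N|=o(|D|)$ as well. Consequently,
$$\int\rho|X|\ge\Big|PD+2\int U_\rho N\Big|=P|D|-o(|D|).$$
Finally, (6.2) with a constant $s=-\alpha<0$ gives $J\ge(1-e^{-\alpha})P|D|-o(|D|)$. Let $\alpha\to\infty$. ∎

## Appendix A. Reduction to a finite chain

**Lemma A.1.** *The limits defining $Z_t$ under $\mathbb P$ exist almost surely. For every Borel set $F$, with $F^\delta$ its $\delta$-neighbourhood and $\delta=Ct^{-1/2}$,*
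$$\mathbb P(Z_t\in F)\le2\,\mathbb P_n(Z_t\in F^\delta)+e^{-ct^2}.$$
*The same inequality holds with $\mathbb P$ and $\mathbb P_n$ exchanged. In particular, an LDP at speed $t$ with a good rate function passes from $\mathbb P_n$ to $\mathbb P$.*

*Proof.* Let $M\ge t^5$ be large and put $R=M^{1/5}$. Consider two open chains whose initial data agree on $[-M,M)$ and whose Lax matrices have norm at most $R$. These norms are conserved.

At interior sites, the differences $w_j=|a_j-a_j'|+|b_j-b_j'|$ satisfy
$$w_j(s)\le CR\int_0^s\max_{|i-j|\le1}w_i(s')\,ds'.$$
Iterate $\lfloor M/3\rfloor$ times and use $Rt\le M^{2/5}$. We obtain $w_j(s)\le e^{-M}$ for $|j|\le M/2$ and $s\le t$.

By Jackson's theorem, a Lipschitz function is within $CM^{-3/10}$ on $[-R,R]$ of a polynomial of degree at most $\sqrt M$. The entries of this polynomial of $L$ that occur in (1.1) differ between the two chains by at most $C^{\sqrt M}e^{-M}$. The energy is polynomial already, and $t\mathsf D_t=q_k(0)-q_0(0)+\int_0^tb_k\,ds$. Hence
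$$|Z_t-Z_t'|\le CM^{-1/10}.\tag{A.1}$$

Under $\mathbb P$, the norm condition holds for all open chains inside $[-2M,2M)$, outside an event of probability $CMe^{-cM^{2/5}}$. Summing (A.1) over dyadic $M$ proves convergence.

Now take $M=\lceil t^5\rceil$, and let $Z_t^{(M)}$ be computed from the open chain on $[-M,M)$. The same summation gives $|Z_t-Z_t^{(M)}|\le Ct^{-1/2}$ outside an event of probability $e^{-ct^2}$. Under $\mathbb P_n$, this follows directly from (A.1).

It remains to compare the laws of the initial data on $[-M,M)$. There, $|P_j-P|\le CM/n$. Under either law, $\max_j|\log a_j|\le t^2$ outside an event of probability $e^{-ct^2}$. When this bound holds, the logarithm of the ratio of the two densities is $O(M^2t^2/n)=o(1)$. ∎

## Appendix B. Bounding the irregular configurations

We prove Lemma 2.5. It suffices to show that, for each fixed $r$, each condition fails with probability at most $e^{-3\ell t/2}$ for large $t$. We can then let $r(t)\le t$ grow sufficiently slowly.

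**(R1).** By Lemma 2.3 and a union bound, the failure probability is at most $e^{-ct^2}+Cn^2e^{-2\ell t}$.

**(R2).** Fix $l$ and set
$$\psi_i=\Big(1+\tfrac14\lambda_i^2+\tfrac12\mathbf 1_{i\ne l}\log^-|\lambda_i-\lambda_l|-\frac{|u_i|}r\Big)_+.$$
Condition on the point $l$ and apply (2.5) to $e^{\psi_i}-1$, $i\ne l$. The integral that appears is at most
$$Cr\int e^{\lambda^2/4}\big(1+|\lambda-\lambda_l|^{-1/2}\big)\bar\rho(\lambda)\,d\lambda\le Cr,$$
uniformly in $\lambda_l$. Also, $e^{\psi_l}$ has bounded expectation. Markov's inequality and a union bound over $l$ give $\sum_i\psi_i\le C_rt$ with the required probability. This implies (R2) for every $T$.

**(R3).** Take a union bound over sets $T$ of size at most $rt$. Use Lemma 2.3 and insert the factor $\exp(rt-\sum_T|u_i|)\ge1$, which makes the integrals over the $u_i$ converge. The failure probability is then at most $e^{(r+C)t}p$, where
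$$p=\operatorname{Prob}\Big(\sum_{i<j\le m}\log^+\frac\epsilon{|\lambda_i-\lambda_j|}>\frac{t^2}{2r}\Big).$$
Here $m=\lfloor rt\rfloor$, and the $\lambda_i$ are independent with a bounded density proportional to $\bar\rho$.

Let $s=\lceil\kappa t\rceil$. Call a *cluster* a set of more than $s$ points lying in an interval of length $2\epsilon$. A cluster exists with probability at most $m2^m(C\epsilon)^s$.

Set $h_j=\sum_{i<j}\log^+(\epsilon/|\lambda_j-\lambda_i|)$ if $\lambda_1,\dots,\lambda_{j-1}$ contain no cluster, and $h_j=0$ otherwise. At most $s$ terms of $h_j$ are nonzero. The inequality of arithmetic and geometric means gives
$$e^{h_j/(2s)}\le1+\frac1s\sum_{i<j}\Big(\frac\epsilon{|\lambda_j-\lambda_i|}\Big)^{1/2}\mathbf 1_{|\lambda_j-\lambda_i|<\epsilon}.$$
Given the earlier points, the right-hand side has expectation at most $1+Cm\epsilon/s$. This is at most $2$ for small $\epsilon$. Therefore
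$$p\le m2^m(C\ep)^s+2^me^{-t^2/(4rs)},\qquad\ep:=\epsilon.$$
Choosing first $\kappa$ and then $\epsilon=\epsilon_r$ small enough gives $p\le e^{-(r+C+2\ell)t}$, as required. ∎
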